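# Pseudomodes beyond the WKB method: the resolvent bound $\exp(Ch^{-d})$ is optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a non-self-adjoint semi-classical operator with analytic coefficients in dimension $d$, WKB pseudomodes give the lower bound $e^{c/h}$ for the norm of the resolvent, whereas the general upper bound away from the spectrum is $e^{Ch^{-d}}$. We show that the upper bound is attained in every dimension. The examples are small, $h$-independent, analytic perturbations of standard models, and they leave the eigenvalues unchanged. We also determine the extremal constant in the exponent. A large-energy version holds for polyharmonic operators with an explicit entire potential.

## 1. Introduction

### 1.1. Context and motivation

A *pseudomode* of a closed operator $H$ at $z$, with error $\varepsilon$, is a vector $\Psi\ne0$ such that $\|(H-z)\Psi\|\le\varepsilon\|\Psi\|$. Off the spectrum, the infimum of the possible errors is $\|(H-z)^{-1}\|^{-1}$. To know the pseudospectra of $H$, one must therefore know both where pseudomodes exist and how accurate they can be.

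The main source of pseudomodes is the WKB method. Davies [7] applied it to semi-classical Schrödinger operators on the line. Dencker, Sjöstrand and Zworski [8] treated general symbols in every dimension and obtained the error $e^{-c/h}$ in the analytic case. Krejčiřík and Siegl [16] gave a direct construction at large energies. Nguyen Duc [20] carried it over to biharmonic operators, asking whether the WKB method describes the pseudospectrum near infinity. In dimension one, matching resolvent estimates near the boundary of the pseudospectrum are available [2, 3, 5].

In the interior, and in dimension $d\ge2$, much less is known. Let $P_h=p^w(x,hD)$ have an analytic symbol that is elliptic at infinity. Let $z$ be a value of $p$ at which the construction of [8] applies, and suppose that $z$ stays away from the spectrum. The known estimates are
$$
e^{c/h}\le\|(P_h-z)^{-1}\|\le e^{Ch^{-d}},\tag{1.1}
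$$
where the upper bound comes from determinants (see [8, 18] and the introduction of [14]). Hitrik, Sjöstrand and Viola [14] drew attention to the gap in (1.1); see also Hitrik's contribution to [1]. They closed it for elliptic quadratic operators, for which the WKB order $e^{C/h}$ is the true one in every dimension. To our knowledge, the general question has remained open:

> Can pseudomodes be essentially more accurate than the WKB ones, and is the bound $e^{Ch^{-d}}$ ever attained?

We answer both parts affirmatively, in four theorems.

- Theorem 2.1 concerns large energies. An explicit small periodic perturbation of $(-\Delta)^m+ix_1$ raises the order of growth of the resolvent from $1+\frac1{2m}$ to $1+\frac d{2m}$, while the spectrum stays empty.
- Theorem 2.2 attains $e^{ch^{-d}}$ for $(-h^2\Delta)^m+V$ on the torus, with an explicit analytic potential.
- Theorem 2.3 attains it in the setting of (1.1), for second-order operators on $\mathbb R^d$ with compact resolvent. In particular, the bound of [14] is destroyed by an arbitrarily small analytic potential.
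- Theorem 2.4 shows that no small isospectral perturbation can improve the constant in Theorem 2.3.

The mechanism is the following. Each unperturbed operator splits into one-dimensional blocks, about $h^{1-d}$ of which have an inverse of size $e^{c/h}$. The norm of a direct sum is the *maximum* of these gains. Our perturbation passes the output of each block to the next one and never back. The eigenvalues then stay in place, and the maximum is replaced by the *product*.

It is well known that triangular perturbations preserve spectra or resonances; see Gasymov [10], Guillemin and Uribe [12], Christiansen [6] and Autin [4]. What is new here is their effect on the resolvent. Lemma 3.2 is an elementary relative of the avalanche principle [11]. The random coefficients of Section 5 are in the spirit of Hager [13], and the proof of Theorem 2.4 follows the determinant estimates of Melin and Sjöstrand [19].

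Two limitations should be stated. Theorem 2.3 holds for almost every $z$, and for $d\ge3$ its perturbation contains first-order terms. We do not know whether a confining scalar potential alone can attain $e^{ch^{-d}}$ on $\mathbb R^d$ when $d\geq3$.

### 1.2. Notation and conventions

1. Throughout, $d\ge2$ and $m\ge1$ are integers, $0<h\le1$, $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $D=-i\nabla$.
2. The symbol $\prec$ on $\mathbb Z^{d-1}$ denotes the lexicographic order.
3. For a bounded operator $R$, we put $s_1(R)=\|R\|$ and let $s_2(R)$ be the distance from $R$ to the operators of rank at most one. The product $s_1(R)s_2(R)=\|R\wedge R\|$ is submultiplicative.
4. Two operators with compact resolvent are *isospectral* if they have the same eigenvalues with the same algebraic multiplicities.
5. If $b(x)=\int e^{i\nu\cdot x}\,d\varrho(\nu)$ for a complex measure $\varrho$, we put $\|b\|_\kappa=\int e^{\kappa|\nu|}\,d|\varrho|(\nu)$. When this is finite, $b$ is holomorphic and bounded by $\|b\|_\kappa$ in $\{|\operatorname{Im}x|<\kappa\}$.
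6. We write $N_h=-h^2\Delta+|x|^2$, with domain $\mathcal D=\{u\in H^2:|x|^2u\in L^2\}$, and $a_j=x_j+h\partial_j$. In the Hermite basis of the variable $x_j$ we have $a_j^*e_n=\sqrt{2h(n+1)}\,e_{n+1}$.

### 1.3. Plan of the paper

Section 2 contains the theorems and some examples. Section 3 sets up the abstract construction. The explicit potentials are treated in Section 4 and the confining operators in Section 5. Two technical lemmas are proved in Appendix A.

## 2. Statements, results and applications

### 2.1. Statements and results

#### 2.1.1. Large pseudoeigenvalues

Write $x=(x_1,y)$ and define the entire periodic function
$$
q(x)=\sum_{n\in\mathbb Z}\ \sum_{k\in\mathbb Z^{d-1},\,k\succ0}e^{-n^2-|k|^2}e^{i(nx_1+k\cdot y)}.
$$
In $L^2(\mathbb R^d)$ or in $L^2(\mathbb R\times\mathbb T^{d-1})$, consider the operator
$$
\mathscr L_\varepsilon=(-\Delta)^m+ix_1-\varepsilon q(x)
$$
on its maximal domain. With $\omega_j$ the volume of the unit ball of $\mathbb R^j$, put
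$$
G_j(\alpha)=\int_{\mathbb R^j}(\alpha-|\xi|^{2m})_+\,d\xi=\frac{2m\,\omega_j}{2m+j}\,\alpha^{1+\frac j{2m}}.
$$

**Theorem 2.1.** *The spectrum of $\mathscr L_\varepsilon$ is empty for every $\varepsilon\ge0$. As $\alpha\to+\infty$,*
$$
\log\|(\mathscr L_0-\alpha)^{-1}\|=G_1(\alpha)+O(\alpha),
$$
*whereas for each fixed $\varepsilon>0$,*
$$
\log\|(\mathscr L_\varepsilon-\alpha)^{-1}\|=G_d(\alpha)+O\big(\alpha^{1+\frac{d-1}{2m}}\big).\tag{2.1}
$$
*Moreover, for $\varepsilon>0$ and uniformly in $\beta\in\mathbb R$,*
$$
\int_{|\lambda-\alpha-i\beta|<1}\Big|\log\|(\mathscr L_\varepsilon-\lambda)^{-1}\|-G_d(\alpha)\Big|\,d^2\lambda=O\big(\alpha^{1+\frac{d-1}{2m}}\big).\tag{2.2}
$$

On the cylinder, $G_d(\alpha)$ is proportional to the phase-space volume of $\{|\xi|^{2m}+|x_1|\le\alpha\}$. It is thus the large-energy counterpart of $h^{-d}$.

#### 2.1.2. Semi-classical setting on the torus

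For $\kappa\ge0$ and $\varepsilon>0$ let
$$
V(x)=-e^{ix_1}-\varepsilon\sum_{\nu=(n,k)\in\mathbb Z^d,\ k\succ0}e^{-\kappa|\nu|-|\nu|^{1/2}}e^{i\nu\cdot x}.
$$
This potential is smooth for $\kappa=0$ and analytic for $\kappa>0$.

**Theorem 2.2.** *The operator $H_h=(-h^2\Delta)^m+V$ in $L^2(\mathbb T^d)$ is isospectral to $(-h^2\Delta)^m$. For $z\in(-1,0)$ put*
$$
\Theta(z)=\int_{\mathbb R^d}\log^+\frac1{|\xi|^{2m}-z}\,d\xi>0.
$$
*Then, with $C$ depending only on $d$,*
$$
\Theta(z)-C\kappa\le\liminf_{h\to0}h^d\log\|(H_h-z)^{-1}\|\le\limsup_{h\to0}h^d\log\|(H_h-z)^{-1}\|\le\Theta(z).
$$

#### 2.1.3. Semi-classical setting on $\mathbb R^d$

We consider $P_h=P_h^0+Q_h$ on the domain $\mathcal D$ in two cases.

**(A)** The rotated oscillator in the plane ($d=2$), perturbed by a potential:
$$
P^0_h=-h^2\Delta+2i|x|^2,\qquad Q_h=b(x).
$$

**(B)** The shifted oscillator in any dimension, perturbed by complex electric and magnetic potentials:
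$$
P^0_h=-h^2\Delta+|x|^2+2ix_1,\qquad Q_h=\sum_{j=2}^db_j(x_1,\dots,x_{j-1})\,(x_j-h\partial_j).
$$

For $t\in[0,\infty)^d$ define the following data.

| | $\mu(t)$ | $c(t)$ | $\Omega$ |
|---|---|---|---|
| (A) | $(1+i)(t_1+t_2)$ | $2\sqrt{t_1t_2}$ | $\operatorname{Re}z>0,\ \operatorname{Im}z>0$ |
| (B) | $1+t_1+\dots+t_d$ | $2\sqrt{t_1}$ | $4\operatorname{Re}z>(\operatorname{Im}z)^2$ |

The set $\Omega$ is the interior of the range of the symbol of $P_h^0$. The eigenvalues of $P_h^0$ are the numbers $\mu(t)$ with $t\in h(2\mathbb N_0+1)^d$. They lie on the half-line $\Gamma=\mu([0,\infty)^d)$. For $z\notin\Gamma$ put
$$
\Phi(z)=2^{-d}\int_{[0,\infty)^d}\log^+\frac{c(t)}{|\mu(t)-z|}\,dt.
$$
This function is positive on $\Omega\setminus\Gamma$. Indeed, the integrand is positive at $t_1=t_2=(\operatorname{Re}z+\operatorname{Im}z)/2$ in case (A), and at $t=(1+\operatorname{Re}z,0,\dots,0)$ in case (B). Since $c\le\operatorname{Re}\mu$, the function $\Phi$ vanishes for $\operatorname{Re}z<0$.

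**Theorem 2.3.** *In either case, let $Z\subset\Omega\setminus\Gamma$ be compact and let $0<\varepsilon\le1$. There exist $\kappa>0$ and $h$-independent coefficients with $\|b\|_\kappa\le\varepsilon$, respectively $\|b_j\|_\kappa\le\varepsilon$, with the following properties. The operator $P_h$ is isospectral to $P^0_h$ for every $h$, and for almost every $z\in Z$,*
$$
\Phi(z)-\varepsilon\le\liminf_{h\to0}h^d\log\|(P_h-z)^{-1}\|\le\limsup_{h\to0}h^d\log\|(P_h-z)^{-1}\|\le\Phi(z).
$$

The constant $\Phi(z)$ is extremal, even among non-local and $h$-dependent perturbations.

**Theorem 2.4.** *In either case, let $z\in\Omega\setminus\Gamma$ and $\varepsilon>0$. There is $\delta>0$ with the following property. If $Q_h:\mathcal D\to L^2$ are linear operators such that $\|Q_h(N_h+1)^{-1}\|\le\delta$ and $P_h^0+Q_h$ is isospectral to $P^0_h$, then*
$$
\limsup_{h\to0}h^d\log\|(P^0_h+Q_h-z)^{-1}\|\le\Phi(z)+\varepsilon.
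$$

### 2.2. Applications

**Example 1** (*The biharmonic operator in the plane*). For $\Delta^2+ix_1$, the best pseudomodes at $\alpha\to+\infty$ have error $\exp(-(\frac85+o(1))\alpha^{5/4})$. After $-\varepsilon q$ is added, the error becomes $\exp(-(\frac{2\pi}3+o(1))\alpha^{3/2})$, however small $\varepsilon>0$ is.

**Example 2** (*Instability of the bound for quadratic operators*). By [14, Theorem 1.1], the resolvent of $-h^2\Delta+2i|x|^2$ on $\mathbb R^2$ is $O(e^{C/h})$ on $Z$. Add the potential of Theorem 2.3, with $\varepsilon<\min_Z\Phi$. The eigenvalues do not move. Yet for some $c>0$, the $e^{-c/h^2}$-pseudospectrum covers $Z$ up to a set whose measure tends to zero.

**Example 3** (*Cut-off pseudomodes cannot reach this accuracy*). Suppose that $\Psi$ vanishes on a fixed non-empty open subset of $\mathbb T^d$, as a WKB pseudomode with a cut-off does. For a suitable weight $\varphi$ and large $\tau$, such functions satisfy the classical Carleman estimate $\tau^{3/2}\|e^{\tau\varphi}\Psi\|\le C\|e^{\tau\varphi}\Delta\Psi\|$ (see [17]). Iterating it $m$ times, with $\tau$ a large multiple of $h^{-4/3}$, gives
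$$
\|(H_h-z)\Psi\|\ge e^{-Ch^{-4/3}}\|\Psi\|.
$$
Since $4/3<d$, no refinement of such a local construction can yield Theorem 2.2.

## 3. Cascade construction

### 3.1. Raising perturbations

Let $\mathcal H=\bigoplus_{k\in\mathcal I}\mathcal H_k$ be an orthogonal sum over a countable, totally ordered set. Let $\Pi_k$ be the projection onto $\mathcal H_k$, and put $\Pi_S=\sum_{k\in S}\Pi_k$. We call a bounded operator $K$ *raising* if $\Pi_lK\Pi_k=0$ whenever $l\preceq k$.

**Lemma 3.1.** *Let $A=\bigoplus A_k$ be closed and boundedly invertible, and let $K=QA^{-1}$ be bounded and raising. Suppose that $\|K\Pi_{\mathcal I\setminus S}\|\le1/2$ for a finite set $S$. Then $A+Q$ is boundedly invertible and, for $p=1,2$,*
$$
\prod_{i\le p}s_i\big((A+Q)^{-1}\big)\le\big(2\|A^{-1}\|\big)^p\prod_{k\in S}\prod_{i\le p}\big(1+2s_i(K\Pi_k)\big).\tag{3.1}
$$

*Proof.* The operator $E=(I+K\Pi_{\mathcal I\setminus S})^{-1}$ has norm at most $2$. By its Neumann series, it leaves each space $\bigoplus_{l\succ k}\mathcal H_l$ invariant. Hence the operators $K_k=EK\Pi_k$ satisfy $K_kK_l=0$ for $k\preceq l$. Writing $S=\{k_1\prec\dots\prec k_n\}$, we get
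$$
E(I+K)=I+\sum_{k\in S}K_k=(I+K_{k_1})\cdots(I+K_{k_n}).
$$
Since $(I+K_k)^{-1}=I-K_k$, it follows that
$$
(A+Q)^{-1}=A^{-1}(I-K_{k_n})\cdots(I-K_{k_1})E.
$$
Now use submultiplicativity and $s_i(I-K_k)\le1+2s_i(K\Pi_k)$. ∎

In all our applications, $\|K\Pi_{\mathcal I\setminus S}\|$ can be made arbitrarily small by enlarging $S$. This is automatic if $K$ is compact. The lemma then applies to $tQ$ for every $t\in\mathbb C$. So $K$ has spectral radius zero, and
$$
(A+Q)^{-1}=\sum_{n\ge0}A^{-1}(-QA^{-1})^n\tag{3.2}
$$
with convergence in norm.

Suppose in addition that $A$ has compact resolvent and that $Q$ is relatively compact. Replacing $A$ by $A-z$ shows that $\sigma(A+tQ)\subset\sigma(A)$ for all $t$. The Riesz projections are then continuous in $t$ and have constant rank. Thus **$A+Q$ is isospectral to $A$**.

### 3.2. Operators of almost rank one

A non-zero compact operator $R$ has unit singular vectors $u,v$ such that
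$$
R=s_1(R)\langle\cdot,v\rangle u+R',\qquad\|R'\|=s_2(R),\qquad R'v=0,\qquad\operatorname{Ran}R'\perp u.\tag{3.3}
$$

**Lemma 3.2.** *Let $R_0,\dots,R_n$ be non-zero compact operators with singular vectors $u_l,v_l$. Let $\|B\|\le1$ and $0<\delta\le1$. Suppose that, for all relevant $l$,*
$$
s_1(R_l)\ge8\delta^{-2}s_2(R_l),\qquad|\langle Bu_l,v_{l+1}\rangle|\ge\delta.
$$
*Then $\|R_nBR_{n-1}\cdots BR_0\|\ge(\delta/2)^n\prod_ls_1(R_l)$.*

*Proof.* We show by induction that $R_lB\cdots BR_0v_0=\gamma_l(u_l+r_l)$, where
$$
r_l\perp u_l,\qquad\|r_l\|\le\delta/2,\qquad|\gamma_l|\ge(\delta/2)^l\prod_{i\le l}s_1(R_i).
$$
This holds for $l=0$. By (3.3), the component of $R_{l+1}B(u_l+r_l)$ along $u_{l+1}$ has norm at least $s_1(R_{l+1})\delta/2$. The orthogonal component has norm at most $2s_2(R_{l+1})$. The ratio of the second to the first is at most $\delta/2$, which completes the step. ∎

The next lemma describes the one-dimensional blocks. It is proved in Appendix A.

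**Lemma 3.3.** *Consider the matrix on $\ell^2(\mathbb N_0)$ with diagonal entries $d_n$, entries $c_n\ne0$ in the positions $(n,n-1)$, and zeros elsewhere. Suppose that, for some $M,C\ge1$:*

1. *$|d_n|\ge1/C$ for all $n$, and $|d_n|\le C$ for $n\le M$;*
2. *$|c_n|\le\frac34|d_n|$ for $n>M$;*
3. *$\{n\ge1:|c_n|>|d_n|\}$ is an interval of integers, possibly empty.*

*Put $\gamma=\sum_{n\ge1}\log^+|c_n/d_n|$. Then the triangular inverse $R$ of the matrix is bounded and, with $C'$ depending only on $C$,*
$$
e^\gamma/C\le s_1(R)\le C'Me^\gamma,\qquad s_2(R)\le C'M.
$$

## 4. Pseudomodes for polyharmonic operators

For the explicit potentials and a real spectral parameter, every term of (3.2) preserves positivity on the Fourier side. A single term therefore gives a lower bound.

### 4.1. Large pseudoeigenvalues (Proof of Theorem 2.1)

We estimate the blocks, deduce the upper bound, construct the pseudomode, and finally pass to complex $\lambda$.

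**(1) The blocks.** Let $(t,\eta)$ be the Fourier variables dual to $(x_1,y)$. For fixed $\eta$, the operator $\mathscr L_0$ becomes $-\partial_t+(t^2+|\eta|^2)^m$ in $L^2(\mathbb R)$. It has no eigenfunctions, and its resolvent $R_\eta(\lambda)$ has the kernel
$$
\mathbf 1_{t<s}\,\exp\int_t^s\big(\lambda-(\sigma^2+|\eta|^2)^m\big)\,d\sigma.
$$
Let $\alpha\ge1$ and put
$$
r=\alpha^{1/2m},\qquad\gamma(\eta)=\int_{\mathbb R}\big(\alpha-(t^2+|\eta|^2)^m\big)_+\,dt.
$$
For $\operatorname{Re}\lambda\le\alpha$, the real part of the integrand in the kernel is at most $-1$ when $|\sigma|\ge2r$. So the kernel is bounded by $e^{\gamma(\eta)-(s-t-4r)_+}$. Young's inequality gives
$$
\|R_\eta(\lambda)\|\le5re^{\gamma(\eta)},\qquad\text{and also}\qquad\|R_\eta(\lambda)\|\le\frac1{|\eta|^{2m}-\alpha}\quad\text{if }|\eta|>r.\tag{4.1}
$$

For $|\eta|<r$ put $\rho=(r^2-|\eta|^2)^{1/2}$, $J^+_\eta=[\lfloor\rho\rfloor,\lfloor\rho\rfloor+1]$ and $J_\eta^-=-J^+_\eta$. If $t\in J^-_\eta$ and $s\in J^+_\eta$, then $[t,s]$ differs from $[-\rho,\rho]$ by a set of measure at most $2$. On that set the integrand for $\lambda=\alpha$ is $O(\alpha)$. Therefore
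$$
R_\eta(\alpha)\mathbf 1_{J^+_\eta}\ge e^{\gamma(\eta)-C\alpha}\,\mathbf 1_{J_\eta^-}.\tag{4.2}
$$
The function $\gamma$ is continuous, with maximum $\gamma(0)=G_1(\alpha)$. So (4.1) and (4.2) prove the statements on $\mathscr L_0$.

**(2) The upper bound.** Write $\eta=k+\theta$ with $k\in\mathbb Z^{d-1}$ and $\theta\in[0,1)^{d-1}$. On $\mathbb R^d$, the operator $\mathscr L_\varepsilon$ is a direct integral over $\theta$ of operators in $\bigoplus_kL^2(\mathbb R)$. On the cylinder only $\theta=0$ occurs. All estimates below are uniform in $\theta$.

Multiplication by $q$ is raising in $k$. By (4.1), Lemma 3.1 applies for every $\lambda$, so the spectrum is empty. For large $\alpha$ we may take $S=\{k:|k+\theta|\le2r\}$.

The function $(\alpha-|\xi|^{2m})_+$ is supported in a ball of radius $r$ and has Lipschitz constant $2m\alpha/r$. Hence
$$
\sum_k\gamma(k+\theta)=G_d(\alpha)+O(\alpha r^{d-1}).\tag{4.3}
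$$
In (3.1) with $p=1$, the logarithm of the prefactor is at most $C\alpha r$. As $d\ge2$, we obtain
$$
\log\|(\mathscr L_\varepsilon-\lambda)^{-1}\|\le G_d(\alpha)+C\alpha r^{d-1},\qquad\operatorname{Re}\lambda\le\alpha.\tag{4.4}
$$

**(3) The pseudomode.** Let $k_1\prec\dots\prec k_M$ be all the lattice points with $|k+\theta|<r$, so that $M=O(r^{d-1})$. Put $\eta_j=k_j+\theta$.

The term of $q$ with index $(n,k)$ translates the Fourier variable by $(n,k)$. One of these translations maps $J^-_{\eta_j}\times\{\eta_j\}$ onto $J^+_{\eta_{j+1}}\times\{\eta_{j+1}\}$. Its length is $O(r)$, so its coefficient in $\varepsilon q$ is at least $\varepsilon e^{-Cr^2}\ge e^{-C'\alpha}$.

Let $f$ be the function $\mathbf 1_{J^+_{\eta_1}}$ placed in the block $k_1$, and let $\Psi=(\mathscr L_\varepsilon-\alpha)^{-1}f$ in the fibre $\theta$. All terms of (3.2), applied to $f$, are non-negative. Keep only the contribution that follows the chosen translations through all $M$ blocks. By (4.2),
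$$
\|\Psi\|\ge\exp\Big(\sum_{j=1}^M\gamma(\eta_j)-CM\alpha\Big),\qquad\|(\mathscr L_\varepsilon-\alpha)\Psi\|=1.
$$
Together with (4.3) and (4.4), this proves (2.1).

**(4) Complex $\lambda$.** The function $F(\lambda)=\log\|(\mathscr L_\varepsilon-\lambda)^{-1}\|$ is subharmonic. Translation by $2\pi$ in $x_1$ shows that it is $2\pi i$-periodic.

Apply (4.4) with $\alpha+5$ in place of $\alpha$. For large $C$, the superharmonic function $G_d(\alpha)+C\alpha r^{d-1}-F$ is then non-negative on the disc $|\lambda-\alpha|\le5$. Its mean over this disc is at most its value at the centre, which is $O(\alpha r^{d-1})$ by (2.1). Modulo $2\pi i$, the disc contains the unit disc around any point $\alpha+i\beta$. This gives (2.2). ∎

### 4.2. The torus (Proof of Theorem 2.2)

Order the points $(n,k)\in\mathbb Z^d$ first by $k$ and then by $n$. In the Fourier basis $V$ is raising, so isospectrality follows from Section 3.1.

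Now let $z\in(-1,0)$ and put
$$
w(\nu)=(|h\nu|^{2m}-z)^{-1},\qquad\gamma_k=\sum_{n\in\mathbb Z}\log^+w(n,k).
$$
By Riemann sums, $h^d\sum_k\gamma_k\to\Theta(z)$.

Decompose $A=(-h^2\Delta)^m-e^{ix_1}-z$ into blocks $A_k$, $k\in\mathbb Z^{d-1}$. The entry $(n,l)$ of $A_k^{-1}$ is $\prod_{i=l}^nw(i,k)$ for $n\ge l$, and zero otherwise. Since $w(i,k)\le1/4$ for $|hi|\ge2$, this entry is at most $e^{\gamma_k}4^{-(n-l-4/h)_+}$. Hence
$$
\|A_k^{-1}\|\le Ch^{-1}e^{\gamma_k},\qquad\text{and also}\qquad\|A_k^{-1}\|\le\frac1{|hk|^{2m}-1}\quad\text{if }|hk|>1.
$$
Lemma 3.1, with $S=\{|k|\le C/h\}$, gives
$$
\log\|(H_h-z)^{-1}\|\le\sum_k\gamma_k+O\big(h^{1-d}\log(2/h)\big).
$$

For the lower bound, list in increasing order the indices $k$ with $w(0,k)>1$. There are at most $Ch^{1-d}$ of them. For each of them, $\{n:w(n,k)>1\}$ is an integer interval $[-n_k,n_k]$, and the entry $(n_k,-n_k)$ of $A_k^{-1}$ equals $e^{\gamma_k}$.

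If $k'$ follows $k$ in the list, the distance from $(n_k,k)$ to $(-n_{k'},k')$ is at most $2/h$. The corresponding Fourier coefficient of $-V$ is therefore at least $\varepsilon\exp(-2\kappa/h-\sqrt{2/h})$. All entries in (3.2) are non-negative, so this single path gives
$$
\log\|(H_h-z)^{-1}\|\ge\sum_k\gamma_k-Ch^{1-d}\big(\kappa h^{-1}+h^{-1/2}+|\log\varepsilon|\big).\qquad∎
$$

## 5. Pseudomodes for confining operators

Positivity is no longer available. We instead add one variable at a time, and show at each stage that the resolvent is almost of rank one.

In Sections 5.1–5.4 we assume that $z\in Z$, that $0<\kappa\le1$, and that all coefficients have $\|\cdot\|_\kappa\le1$. Constants depend only on $d$ and $Z$ unless another dependence is displayed. The meaning of "small $h$" may depend on all fixed parameters.

We shall use the standard elliptic estimate, uniform in $h$,
$$
\|h^2\Delta u\|+\||x|^2u\|\le C\big(\|P_hu\|+\|u\|\big),\qquad u\in\mathcal D.\tag{5.1}
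$$
For $P_h^0$ it follows by integration by parts. It extends to $P_h$ and $P_h^*$, because $Q_h$ and $Q_h^*$ are bounded relative to $(N_h+1)^{1/2}$.

### 5.1. The blocks and the upper bound

Put $a_\pm=(a_1\mp ia_2)/\sqrt2$. A direct computation gives
$$
\begin{aligned}
\text{(A)}\quad&e^{i|x|^2/2h}P_h^0e^{-i|x|^2/2h}=(1+i)N_h+2i\,a_+a_-,\\
\text{(B)}\quad&e^{-ix_1/h}P_h^0e^{ix_1/h}=N_h+1+2i\,a_1^*.
\end{aligned}\tag{5.2}
$$

In case (A), for $l\in\mathbb Z$, let $T_l^{(1)}$ be the restriction of $P_h^0-z$ to the space $\mathcal H_l$ of functions $f(|x|)e^{il\arg x}$. Put
$$
\phi_1(s)=\frac14\int_{|s|}^\infty\log^+\frac{\sqrt{E^2-s^2}}{|(1+i)E-z|}\,dE,\qquad s\in\mathbb R.
$$
We shall only use potentials $b$ of angular momentum one, which map $\mathcal H_l$ into $\mathcal H_{l+1}$.

In case (B), for $1\le j\le d$, let $P_h^{(j)}$ be the operator of type (B) in $L^2(\mathbb R^j)$ with coefficients $b_2,\dots,b_j$. For $l\in\mathbb N_0$ and $s\ge0$ put
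$$
T_l^{(j)}=P_h^{(j)}+h(2l+d-j)-z,
$$
$$
\phi_1(s)=\frac12\int_s^\infty\log^+\frac{2\sqrt{E-s}}{|1+E-z|}\,dE,\qquad\phi_{j+1}(s)=\frac12\int_s^\infty\phi_j(s')\,ds'.
$$
Then $T_0^{(d)}=P_h-z$. In the Hermite basis of $x_{j+1}$,
$$
T^{(j+1)}_l=\bigoplus_{n\ge0}T^{(j)}_{l+n}+b_{j+1}a_{j+1}^*.\tag{5.3}
$$

We call $j$ the *level* and write $R_l^{(j)}=(T^{(j)}_l)^{-1}$. The functions $\phi_j$ are continuous and non-increasing in $|s|$, and they vanish for $|s|\ge C_0$. A change of variables gives
$$
\Phi(z)=\tfrac12\int_{\mathbb R}\phi_1(s)\,ds\ \text{ in case (A)},\qquad\Phi(z)=\phi_d(0)\ \text{ in case (B)}.
$$

**Proposition 5.1.** *The operator $P_h$ is isospectral to $P_h^0$, and the upper bound of Theorem 2.3 holds. Moreover, uniformly in $l$ as $h\to0$,*
$$
\log^+s_1(R_l^{(1)})=h^{-1}\big(\phi_1(2hl)+o(1)\big),\tag{5.4}
$$
$$
\log^+s_1(R_l^{(j)})+\log^+s_2(R^{(j)}_l)\le h^{-j}\big(\phi_j(2hl)+o(1)\big).\tag{5.5}
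$$

*Proof.* The potential $b$ in case (A), and the last term of (5.3) in case (B), are raising and relatively compact. Section 3.1 gives isospectrality at every level. In particular all $R_l^{(j)}$ exist.

In case (A) we have $\operatorname{Re}(e^{-i\pi/4}P_h^0)\ge N_h/\sqrt2\ge\sqrt2\,h|l|$ on $\mathcal H_l$. In case (B) we have $\operatorname{Re}P_h^{(j)}\ge-C$. Hence
$$
\|R_l^{(j)}\|\le\frac1{h|l|}\qquad\text{for }h|l|\ge C.\tag{5.6}
$$
It therefore suffices to prove (5.4) and (5.5) for $h|l|\le C$.

By (5.2), $T_l^{(1)}$ is unitarily equivalent to a matrix as in Lemma 3.3, or to its transpose, and the finite sequences form a core. In case (A) the basis consists of the joint eigenvectors of $a_\pm^*a_\pm$ with quantum numbers $n$ and $n+|l|$. The entries are
$$
\begin{aligned}
\text{(A)}\quad&d_n=2h(1+i)(2n+|l|+1)-z,&&|c_n|=4h\sqrt{n(n+|l|)},\\
\text{(B)}\quad&d_n=1+h(2n+2l+d)-z,&&|c_n|=2\sqrt{2hn}.
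\end{aligned}
$$
Conditions 1 and 2 of Lemma 3.3 hold with $M=C/h$, because $\operatorname{dist}(Z,\Gamma)>0$ and $1/\sqrt2<3/4$. Condition 3 holds because $|d_n|^2-|c_n|^2$ is a convex quadratic polynomial in $n$. Finally, $h\gamma$ is a Riemann sum for $\phi_1(2hl)$, up to $o(1)$. This proves (5.4), and (5.5) for $j=1$.

Now apply Lemma 3.1 to (5.3). The operators $K\Pi_n$ have mutually orthogonal ranges, and
$$
s_i(K\Pi_n)\le\sqrt{2h(n+1)}\,s_i(R^{(j)}_{l+n}).
$$
By (5.6) we may take $S=\{n\le C/h\}$. Use (3.1) for $p=1$ and $p=2$, together with (5.5) at level $j$. The left side of (5.5) at level $j+1$ is then at most
$$
O(h^{-j})+\sum_{n\le C/h}h^{-j}\big(\phi_j(2h(l+n))+o(1)\big)=h^{-j-1}\big(\phi_{j+1}(2hl)+o(1)\big).
$$
This proves (5.5), and with it the upper bound in case (B). In case (A), the upper bound follows in the same way from (3.1) with $S=\{|l|\le C/h\}$. ∎

### 5.2. Estimates for the singular vectors

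Fix a level $j<d$ and omit it from the notation. Let $u_l,v_l$ be singular vectors of $R_l$ as in (3.3). They are functions on $\mathbb R^n$, where from now on $n=2$ in case (A) and $n=j$ in case (B). Put $W=2|x|^2$ in case (A) and $W=2x_1$ in case (B).

**Lemma 5.2.** *Suppose that $|2hl|\le C_0$ and $s_1(R_l)\ge1/h$. Then each $f\in\{u_l,v_l\}$ satisfies*
$$
\|h^2\Delta f\|+\||x|^2f\|\le C,\qquad\|e^{\kappa|D|}f\|\le2e^{C\kappa/h}.\tag{5.7}
$$
*At level one, moreover, $\|(W-\operatorname{Im}z)f\|\le C\sqrt h$.*

*Proof.* With $s=1/s_1(R_l)\le h$, we have $T_lu_l=sv_l$ and $T_l^*v_l=su_l$. The first estimate follows from (5.1).

For the second, let $E=e^{\kappa\min(|D|,\Lambda)}$ with $\Lambda<\infty$. The operators $E^{\pm1}$ preserve the form domain of $N_h$. Since the exponent is $\kappa$-Lipschitz, we have $E^{\pm1}x_iE^{\mp1}=x_i+O(1)$. For the same reason, the conjugate by $E$ of any coefficient $b_i$ or $\bar b_i$ has norm at most $\|b_i\|_\kappa\le1$.

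Put $U=Eu_l$ and $U'=Ev_l$. Testing the equation for $u_l$ against $EU$ gives
$$
\big|\,\|hDU\|^2+\zeta\|xU\|^2\big|\le C\big(\|hDU\|+\|xU\|+\|U\|+\|U'\|\big)\|U\|,
$$
where $\zeta=2i$ in case (A) and $\zeta=1$ in case (B). The equation for $v_l$ gives the analogous bound for $U'$. With $Y=\|U\|^2+\|U'\|^2$, we deduce
$$
\|hDU\|^2+\|hDU'\|^2\le C'^2Y.
$$
So the frequencies $|h\xi|\le2C'$ carry at least three quarters of $Y$. Hence $\frac34Y\le2e^{4C'\kappa/h}$, and we let $\Lambda\to\infty$.

At level one, $T_l=\operatorname{Re}T_l+i(W-\operatorname{Im}z)$, where $\operatorname{Re}T_l$ is $-h^2\Delta$ plus a real function. Expanding the square and integrating by parts gives
$$
s^2=\|T_lu_l\|^2\ge\|(W-\operatorname{Im}z)u_l\|^2-2h\|hDu_l\|\,\|u_l\nabla W\|.
$$
The last term is $O(h)$ by (5.7). The same argument applies to $v_l$. ∎

The next lemma, proved in Appendix A, shows that two such functions are coupled by some plane wave.

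**Lemma 5.3.** *Let $u,v\in L^2(\mathbb R^n)$ satisfy $\|e^{\kappa|D|}u\|,\|e^{\kappa|D|}v\|\le e^L$. Suppose that $|u(x)|,|v(x')|\ge e^{-L}$ at two real points with $|x-x'|\le\rho\kappa$. If $L\ge L_0(n,\kappa)$, then*
$$
\sup_{\nu\in\mathbb R^n}e^{-2\kappa|\nu|}\,|\langle e^{i\nu\cdot x}u,v\rangle|\ge e^{-C(n,\rho)L}.
$$

### 5.3. Choice of the coupling

Let $\omega_{p,\nu}$ be independent random variables, uniformly distributed in the unit disc. Put
$$
B(x)=\varepsilon'\sum_{p\ge1}\ \sum_{\nu\in p^{-1}\mathbb Z^n}p^{-n-2}e^{-2\kappa|\nu|}\,\omega_{p,\nu}\,e^{i\nu\cdot x}.
$$
Since $\sum_{\nu\in p^{-1}\mathbb Z^n}e^{-\kappa|\nu|}\le C(\kappa)p^n$, we can fix $\varepsilon'>0$ such that $\|B\|_\kappa\le\varepsilon$ for every outcome.

Given $\eta>0$, put $\tau=\exp(\eta\lfloor1/h\rfloor^j)$. We call an index $l$ *strong at $h$* if
$$
|2hl|\le C_0,\qquad s_1(R_l)\ge\tau^{12},\qquad s_2(R_l)\le\tau.
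$$

**Proposition 5.4.** *There is a constant $C_*$ with the following property. Fix $\eta\ge C_*\kappa$, a point $z\in Z$ and, in case (B), the coefficients $b_2,\dots,b_j$. Then almost surely, for all small $h$,*
$$
|\langle Bu_l,v_{l+1}\rangle|\ge\tau^{-5}\qquad\text{whenever $l$ and $l+1$ are strong at $h$.}
$$

*Proof.* We first estimate the probability for one pair $(h,l)$, then treat a fine net of values of $h$, and finally fill the gaps.

**(1) One pair.** Let $h$ be small, let $l$ and $l+1$ be strong, and put
$$
F(\nu)=e^{-2\kappa|\nu|}|\langle e^{i\nu\cdot x}u_l,v_{l+1}\rangle|,\qquad\delta=\sup F\le1.
$$
By Lemma 5.2, the first hypothesis of Lemma 5.3 holds with $L=C\kappa/h$.

At any level, (5.7) shows that half of the mass of $u_l$, and of $v_{l+1}$, lies in a fixed ball. Each of them therefore has modulus at least $1/C$ somewhere in that ball. Lemma 5.3 with $\rho=C/\kappa$ gives $\delta\ge e^{-C(\kappa)/h}$.

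At level one we can do better. For small $h$, half of each mass lies within distance $\kappa/2$ of the set $\{W=\operatorname{Im}z\}$. In case (B) this set is a point. In case (A) it is a circle, and $|u_l|$ and $|v_{l+1}|$ are radial. In both cases we may take $\rho=1$. So $\delta\ge e^{-C\kappa/h}$, with $C$ independent of $\kappa$.

By (5.7), $F$ is Lipschitz with a uniform constant. Hence there are $p\le C/\delta$ and $\nu\in p^{-1}\mathbb Z^n$ with $F(\nu)\ge\delta/2$. The coefficient of $\omega_{p,\nu}$ in $\langle Bu_l,v_{l+1}\rangle$ then has modulus at least $\varepsilon'\delta^{n+3}/C$. This exceeds $\tau^{-1}$ for small $h$: at level one if $C_*$ is large enough, and at higher levels because $j\ge2$. Conditioning on the other variables, we get
$$
\mathbb P\big(|\langle Bu_l,v_{l+1}\rangle|\le2\tau^{-5}\big)\le4\tau^{-8}.\tag{5.8}
$$

**(2) A net.** For a large integer $M$, the number $\tau=e^{\eta M^j}$ is constant for $h\in(\frac1{M+1},\frac1M]$. Divide this interval into at most $\tau^7$ pieces of length at most $\tau^{-7}$. For each $l$ and each piece, select a point $h'$ of the piece at which $l$ and $l+1$ are strong, if there is one. The selection does not depend on $B$.

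There are at most $CM\tau^7$ selected pairs. The probability that the event in (5.8) occurs for one of them is at most $CMe^{-\eta M^j}$, which is summable in $M$. By the Borel–Cantelli lemma, almost surely none of these events occurs for large $M$.

**(3) All small $h$.** Let $l$ and $l+1$ be strong at $h$. Let $u',v'$ be the vectors $u_l,v_{l+1}$ belonging to the selected point $h'$ of the same piece. By (5.7), changing $h'$ to $h$ changes $T_lu'$ by at most $CM|h-h'|$. Thus, at the parameter $h$,
$$
\|T_lu'\|\le\tau^{-12}+CM\tau^{-7}.
$$
Apply (3.3) to $u'=R_lT_lu'$. The component of $u'$ orthogonal to $u_l$ has norm at most $\tau\|T_lu'\|\le CM\tau^{-6}$. Taking adjoints gives the same bound for the component of $v'$ orthogonal to $v_{l+1}$. Therefore, for large $M$,
$$
|\langle Bu_l,v_{l+1}\rangle|\ge|\langle Bu',v'\rangle|-CM\tau^{-6}\ge\tau^{-5}.\qquad∎
$$

### 5.4. Lower bound (Proof of Theorem 2.3)

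Consider the following property of a point $z\in Z$ at level $j$:
$$
\log^+\|R^{(j)}_l\|\ge h^{-j}\big(\phi_j(2hl)-C_j\kappa\big)\quad\text{for all small $h$ and all $l$.}\tag{5.9}
$$
By (5.4), it holds at level one for every $z$, with $C_1=1$.

Suppose that (5.9) holds at $z$ for some level $j<d$, and put $\eta=(C_j+C_*+1)\kappa$. Subtracting (5.9) from (5.5) shows that $s_2(R_l^{(j)})\le\tau$ for small $h$. Hence every $l$ with $\phi_j(2hl)\ge13\eta$ is strong. By the monotonicity of $\phi_j$, these indices form an integer interval $\mathcal J$.

Proposition 5.4 and Lemma 3.2, with $\delta=\tau^{-5}$, now apply. Almost surely, for all small $h$ and all $[l_0,l_1]\subset\mathcal J$,
$$
\log\big\|R^{(j)}_{l_1}B\cdots BR^{(j)}_{l_0}\big\|\ge\sum_{l=l_0}^{l_1}\log\big(\tau^{-6}\|R_l^{(j)}\|\big)\ge h^{-j}\sum_{l=l_0}^{l_1}\big(\phi_j(2hl)-13\eta\big).\tag{5.10}
$$
Here, in case (A), $R_l^{(1)}$ is extended by zero on $\mathcal H_l^\perp$.

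*Case (A).* Let $O_\theta$ be the rotation by the angle $\theta$, and take
$$
b(x)=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}B(O_\theta x)\,d\theta.
$$
Then $\|b\|_\kappa\le\varepsilon$ and $b\,\Pi_l=\Pi_{l+1}B\,\Pi_l$. By (3.2), the product in (5.10) is, up to sign, the block $\Pi_{l_1}(P_h-z)^{-1}\Pi_{l_0}$. Taking $[l_0,l_1]=\mathcal J$ gives, almost surely and for small $h$,
$$
\log^+\|(P_h-z)^{-1}\|\ge h^{-1}\sum_{l\in\mathbb Z}\big(\phi_1(2hl)-13\eta\big)_+\ge h^{-2}\big(\Phi(z)-C\kappa\big).\tag{5.11}
$$
This is also true if $\mathcal J$ is empty.

*Case (B).* Take $b_{j+1}=B$, let $l_0\in\mathcal J$, and put $l_1=\max\mathcal J=l_0+k$. By (5.3) and (3.2), the block $(k,0)$ of $R^{(j+1)}_{l_0}$ equals the product in (5.10) times $(-1)^k\sqrt{(2h)^kk!}$. We have $(2h)^kk!\ge e^{-1/(2h)}$. Hence, almost surely and for small $h$,
$$
\log^+\|R_{l_0}^{(j+1)}\|\ge h^{-j}\sum_{l\ge l_0}\big(\phi_j(2hl)-13\eta\big)_+-h^{-1}\ge h^{-j-1}\big(\phi_{j+1}(2hl_0)-C_{j+1}\kappa\big).\tag{5.12}
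$$
If $l_0\notin\mathcal J$, the sum vanishes and (5.12) remains true. This is (5.9) at level $j+1$, with $C_{j+1}$ independent of $\kappa$.

*Conclusion.* The resolvents depend continuously on $z$ and on $(\omega_{p,\nu})$. So the set of pairs $(z,\omega)$ for which (5.11), respectively (5.12), holds for all small $h$ is a Borel set. By Fubini's theorem, a single outcome works for almost every $z$.

In case (B) we fix $b_2,\dots,b_d$ successively in this way. In both cases we obtain, for almost every $z\in Z$,
$$
\liminf_{h\to0}h^d\log^+\|(P_h-z)^{-1}\|\ge\Phi(z)-C\kappa.
$$
The constant $C$ depends only on $d$ and $Z$. We may therefore choose $\kappa$ at the outset so that $C\kappa<\min(\varepsilon,\min_Z\Phi)$. The other assertions are contained in Proposition 5.1. ∎

### 5.5. Optimality of the constant (Proof of Theorem 2.4)

Put $n=d+1$. Choose $z_*\le-1$ so negative that the points $z_j=z_*+e^{2\pi ij/n}(z-z_*)$ lie in the open left half-plane for $1\le j<n$. Note that $z_0=z$. Let
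$$
g(\zeta)=1-\Big(\frac{z-z_*}{\zeta-z_*}\Big)^n=\prod_{j=0}^{n-1}\frac{\zeta-z_j}{\zeta-z_*}.
$$

Write $P=P_h^0+Q_h$. The operator $P_h^0$ is m-accretive. By (5.1), $P-z_*$ is invertible for small $\delta$, and
$$
\|(N_h+1)(P-z_*)^{-1}\|\le C,\qquad\big\|(N_h+1)\big[(P-z_*)^{-1}-(P^0_h-z_*)^{-1}\big]\big\|\le C\delta.
$$
Put $K=g(P)^*g(P)-I$, and let $K_0$ be the same expression for $P_h^0$. Since $\operatorname{tr}(N_h+1)^{-n}\le Ch^{-d}$, Hölder's inequality for Schatten norms gives
$$
\|K\|\le C,\qquad\|K\|_{\rm tr}\le Ch^{-d},\qquad\|K-K_0\|_{\rm tr}\le C\delta h^{-d}.\tag{5.13}
$$

No $z_j$ lies on $\Gamma$, so $g(P)$ is invertible. The identity $1-w^n=(1-w)(1+\dots+w^{n-1})$ shows that $\|(P-z)^{-1}\|\le C\|g(P)^{-1}\|$.

For $0<\rho<1$ let $f_\rho(s)=\frac12\log\max(1+s,\rho^2)$. Summing over the eigenvalues $\sigma$ of $|g(P)|$, we have
$$
\log\big(\rho\|g(P)^{-1}\|\big)\le\sum_\sigma\log^+\frac\rho\sigma=\operatorname{tr}f_\rho(K)-\log|\det g(P)|.\tag{5.14}
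$$

By isospectrality and Lidskii's theorem, the determinant is the product of $g$ over the eigenvalues of $P^0_h$. Hence
$$
h^d\log|\det g(P)|\longrightarrow I_0:=2^{-d}\int_{[0,\infty)^d}\log|g(\mu(t))|\,dt.
$$

Let $p_0$ be the symbol of $P_h^0$. By the standard calculus [9, Chapters 7–9], $K_0$ is an $h$-pseudodifferential operator with symbol in $S(\langle(x,\xi)\rangle^{-2n})$ and principal symbol $k_0=|g(p_0)|^2-1$. Consequently $(2\pi h)^d\operatorname{tr}K_0^p\to\int k_0^p\,dx\,d\xi$ for every integer $p\ge1$. Approximate the continuous function $f_\rho(s)/s$ uniformly by polynomials and use (5.13). For $\delta$ small, depending on $\rho$ and $\varepsilon$, this gives
$$
\limsup_{h\to0}h^d\operatorname{tr}f_\rho(K)\le(2\pi)^{-d}\int\log\max(|g(p_0)|,\rho)\,dx\,d\xi+\frac\varepsilon2.
$$
As $\rho\to0$, the first term on the right decreases to $I_1:=(2\pi)^{-d}\int\log|g(p_0)|\,dx\,d\xi$.

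It remains to compute $I_1-I_0$. Make the shift in $\xi$ corresponding to (5.2). Write the symbols of $a_\pm$ in case (A), or of the $a_j$ in case (B), in the form $\sqrt{t_j}\,e^{i\theta_j}$. Then
$$
dx\,d\xi=2^{-d}\,dt\,d\theta,\qquad p_0=\mu(t)+ic(t)e^{i\vartheta},
$$
where $\vartheta=\theta_1+\theta_2$ in case (A) and $\vartheta=-\theta_1$ in case (B). By Jensen's formula, the mean of $\log|p_0-w|$ over the angles is
$$
\log|\mu(t)-w|+\log^+\frac{c(t)}{|\mu(t)-w|}.
$$
Since $\Phi$ vanishes in the left half-plane,
$$
I_1-I_0=\sum_{j=0}^{n-1}\Phi(z_j)-n\Phi(z_*)=\Phi(z).
$$
Choosing first $\rho$ and then $\delta$ in (5.14) proves the theorem. ∎

## Appendix A. Bidiagonal matrices and the overlap estimate

*Proof of Lemma 3.3.* Let $\pi_n=\prod_{i=1}^n(-c_i/d_i)$. The entries of $R$ are $R_{nl}=\pi_n/(\pi_ld_l)$ for $n\ge l$, and zero otherwise.

Write the interval in condition 3 as $(n_-,n_+]$, with $n_\pm=0$ if it is empty. Then $n_+\le M$. The sequence $|\pi_n|$ is non-increasing on $[0,n_-]$, increasing on $[n_-,n_+]$ and non-increasing afterwards. Moreover $|\pi_{n_+}/\pi_{n_-}|=e^\gamma$. Hence
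$$
|R_{n_+n_-}|\ge e^\gamma/C,\qquad|R_{nl}|\le Ce^\gamma(3/4)^{(|n-l|-M)_+}.
$$
With Schur's test, this gives both bounds on $s_1(R)$.

Let $F$ be the rank-one matrix with entries $\pi_n/(\pi_ld_l)$ for $n\ge n_-$ and $l\le n_+$, and zeros elsewhere. An entry of $R-F$ can be non-zero only if
$$
l\le n<n_-,\qquad\text{or}\qquad n_+<l\le n,\qquad\text{or}\qquad n_-\le n<l\le n_+.
$$
In each case its modulus is $|\pi_n/(\pi_ld_l)|$, and $|\pi_n/\pi_l|\le1$ by monotonicity. Using also condition 2, we get $|(R-F)_{nl}|\le C(3/4)^{(|n-l|-M)_+}$. Schur's test gives $s_2(R)\le C'M$. ∎

*Proof of Lemma 5.3.* The functions $u$ and $v^*(\zeta)=\overline{v(\bar\zeta)}$ are holomorphic for $|\operatorname{Im}\zeta|<\kappa$. By the Cauchy–Schwarz inequality, they are bounded by $C(n,\kappa)e^L\le e^{2L}$ for $|\operatorname{Im}\zeta|<\kappa/2$. Thus
$$
L^{-1}\log|u(x+\kappa\zeta)|\qquad\text{and}\qquad L^{-1}\log|v^*(x+\kappa\zeta)|
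$$
are subharmonic and at most $2$ in the tube $\{|\operatorname{Im}\zeta|<1/2\}\subset\mathbb C^n$. Each is at least $-1$ somewhere in the compact set $\{\zeta\in\mathbb R^n:|\zeta|\le\rho\}$.

On a connected open set, a sequence of subharmonic functions that is bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [15, Theorem 4.1.9]. So the family of all functions with the properties just listed is bounded in $L^1_{\rm loc}$. Averaging over the ball $|\zeta|<1/4$, we find a point $\zeta_0$ in it such that $w=uv^*$ satisfies
$$
|w(x+\kappa\zeta_0)|\ge e^{-C'L},\qquad C'=C'(n,\rho).
$$

On $\mathbb R^n$ we have $w=u\bar v$, with Fourier transform $\widehat w(\nu)=\langle e^{-i\nu\cdot x}u,v\rangle$. Plancherel's theorem gives $|\widehat w(\nu)|\le e^{2L-\kappa|\nu|}$. If $\delta$ denotes the supremum in the lemma, we also have $|\widehat w(\nu)|\le\delta e^{2\kappa|\nu|}$. Taking the geometric mean with weights $5/6$ and $1/6$,
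$$
|\widehat w(\nu)|\le\delta^{1/6}e^{5L/3}e^{-\kappa|\nu|/2}.
$$
Fourier inversion at the point $x+\kappa\zeta_0$ now yields
$$
e^{-C'L}\le\int|\widehat w(\nu)|\,e^{\kappa|\nu|/4}\,d\nu\le C(n,\kappa)\,\delta^{1/6}e^{5L/3}\le\delta^{1/6}e^{2L}.
$$
Therefore $\delta\ge e^{-6(C'+2)L}$. ∎
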